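\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Even random walks and the best constants in Khinchin's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best constant in Khinchin's inequality between the $L_p$ and $L_q$ norms of Rademacher sums for all $0<q\leq 2$ and $q<p\leq 4$, as well as for all $p>q$ when $\frac65\leq q\leq 2$. It equals the supremum of the ratio of these norms over simple random walks of even length. This can exceed both the Gaussian ratio and the ratio for two signs. The same constant is optimal for complex and Euclidean coefficients.
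\end{abstract}

\maketitle

\section{Introduction}

Let $\e_1,\e_2,\dots$ be independent symmetric random signs and write $\|X\|_r=(\E|X|^r)^{1/r}$. Khinchin's inequality \cite{Kh} says that for $0<q<p$, all sums $S=\sum_j a_j\e_j$ with real coefficients satisfy
\begin{equation}\label{eq:Kh}
\|S\|_p\leq C_{p,q}\|S\|_q .
\end{equation}
Here $C_{p,q}$ denotes the best constant, and we are concerned with its value. Put $S_n=\e_1+\dots+\e_n$ and $\gamma_r=\|g\|_r$, where $g$ is standard Gaussian. Testing \eqref{eq:Kh} on $S_2$, and on $S_n$ with $n\to\infty$, gives
\begin{equation}\label{eq:two}
C_{p,q}\geq\max\left\{2^{1/q-1/p},\ \gamma_p/\gamma_q\right\}.
\end{equation}

When one of the exponents is $2$, the answer is classical. Szarek \cite{Sz} proved that $C_{2,1}=\sqrt2$, and Haagerup \cite{H} (see also \cite{NP, M}) showed that if $\sum a_j^2=1$, then
\begin{equation}\label{eq:Haa}
\|S\|_p\leq\gamma_p\quad(p\geq2),\qquad \|S\|_q\geq\min\{2^{1/2-1/q},\gamma_q\}\quad(0<q\leq2).
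\end{equation}
The first term is the minimum for $q\leq p_0=1.847\ldots$ and the second for $p_0\leq q\leq 2$. Comparison with a Gaussian of the same variance is also the theme of the tail bounds of Pinelis \cite{P}, and of their extension to complex coefficients by Chasapis, Liu and Tkocz \cite{CLT}, which was our starting point.

Much less is known when the variance is not one of the two moments. Nayar and Oleszkiewicz \cite{NO} proved that $C_{p,q}=\gamma_p/\gamma_q$ for even integers $p>q$. Bara\'nski, Murawski, Nayar and Oleszkiewicz \cite{BMNO} proved that
\begin{equation}\label{eq:BMNO}
C_{p,4}=\gamma_p/\gamma_4,\qquad p\geq4
\end{equation}
(see \cite{GQ} for related results with a fixed number of summands). The recent inequality $\E|S|^3\leq2\,\E|S|\,\E S^2$ of Tang and Tkocz \cite{TT}, together with Szarek's, gives $C_{3,1}=2^{2/3}$. In each of these cases \eqref{eq:two} is an equality.

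We treat exponents $q\leq2$, where the lattice structure of a sum competes with the central limit theorem. It turns out that \eqref{eq:two} can be strict. The results are stated in Section 2 and proved in Section 3. Section 4 describes what remains open.

\section{Results}

\subsection{Extremality of even walks}

Define
\[
C^*_{p,q}=\sup_{n=2,4,6,\dots}\frac{\|S_n\|_p}{\|S_n\|_q}.
\]
This number lies between the two sides of \eqref{eq:two}.

\begin{theorem}\label{thm:main}
Let $0<q\leq2$ and $q<p\leq4$. Then $C_{p,q}=C^*_{p,q}$. If moreover $p\leq2$, then $C_{p,q}=\max\{2^{1/q-1/p},\gamma_p/\gamma_q\}$.
\end{theorem}

Walks of intermediate length cannot be omitted. For $p=4$ and $q=1.05$,
\[
\frac{\gamma_p}{\gamma_q}=1.626\ldots,\qquad \frac{\|S_2\|_p}{\|S_2\|_q}=1.627\ldots,\qquad \frac{\|S_4\|_p}{\|S_4\|_q}=1.635\ldots.
\]

\subsection{Large exponents and vector coefficients}

For $q$ away from $1$, the restriction on $p$ can be removed.

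\begin{corollary}\label{cor:all-p}
Let $\frac65\leq q\leq2$. Then $C_{p,q}=C^*_{p,q}$ for every $p>q$, and this constant equals $\gamma_p/\gamma_q$ for $p\geq4$.
\end{corollary}

A standard averaging argument transfers the results to the setting of \cite{CLT}.

\begin{corollary}\label{cor:vec}
For $p,q$ as in Theorem \ref{thm:main} or Corollary \ref{cor:all-p}, and vectors $v_j$ in a Euclidean space, the length $X=|\sum_j\e_jv_j|$ satisfies $\|X\|_p\leq C^*_{p,q}\|X\|_q$.
\end{corollary}

Our proof starts from Haagerup's method: Fourier formulae for moments and the AM--GM inequality compare $S$ with walks of real, not necessarily integer, length. Haagerup uses the weights $a_j^2$. We choose instead the weights for which all these walks have the same $L_p$ norm. The difficulty is that a walk of fractional length may have a larger ratio than every genuine even walk. We show that the excess is a small fraction of the contribution of the secondary peaks of its characteristic function. If $S$ has no comparable peak, then the deficit in the AM--GM inequality covers the excess. If it has one, then its coefficients are close to an even number of equal ones, and we compare $S$ with that walk directly. Reading arithmetic structure off large values of a characteristic function is an idea familiar from Hal\'asz's work \cite{Hal}.

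\section{Proofs}

We always assume $a_1\geq a_2\geq\dots>0$ and write $\phi(t)=\prod_j\cos(a_jt)$ and $G(t)=e^{-t^2/2}$. Integrals without limits are over $t\in(0,\infty)$, and $\psi=\Gamma'/\Gamma$.

\subsection{Auxiliary results}

\begin{lemma}\label{lm:interp}
If $\|X\|_p\leq2^{1/q-1/p}\|X\|_q$ for some $q<p$, then the same holds for all $q'<p'$ with $q'\leq q$ and $p'\leq p$.
\end{lemma}
\begin{proof}
The function $\log\|X\|_r+\frac1r\log2$ is convex in $1/r$, so the slopes of its chords increase with both endpoints.
\end{proof}

The same convexity gives the upper bound in
\begin{equation}\label{eq:S4}
\sqrt2\leq\|S_4\|_r/\|S_2\|_r=(1+2^{r-2})^{1/r}\leq\tfrac32,\qquad1\leq r\leq4,
\end{equation}
and the lower bound is the AM--GM inequality.

From now on $r\in[1,4)\setminus\{2\}$. Set $A_r=(2-r)c_r$, where $c_r=2^{r/2-1}/\Gamma(2-\frac r2)$. Note that $c_1=\sqrt{2/\pi}$ and $c_2=1$. The derivative $(\log c_r)'=\frac12(\log2+\psi(2-\frac r2))$ decreases, and at $r=1,\ 1.84,\ 2$ it is positive and less than $0.365,\ 0.121,\ 0.06$, respectively.

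For a bounded function $f(t)=1-\sigma^2t^2/2+O(t^4)$, let
\[
\cN_r[f]=rA_r\int\Big(1-f(t)-\1_{r>2}\,\sigma^2t^2/2\Big)t^{-r-1}.
\]
If $f$ is the characteristic function of a symmetric $X$, this equals $\cN_r(X):=\E|X|^r/\gamma_r^r$ (see \cite{H}). For $0<w\leq\frac12$, put
\[
f_w(t)=|\cos(t\sqrt w)|^{1/w},\qquad g_w(t)=f_w(t)\1_{t\sqrt w\leq\pi/2},\qquad N_r(w)=\cN_r[f_w].
\]
Thus $N_r(1/n)=\cN_r(S_n/\sqrt n)$ for even $n$.

Given weights $w_j\in(0,\frac12]$ with sum $1$, write $a_j=\sigma_j\sqrt{w_j}$ and $h_j(t)=|\cos(a_jt)|^{1/w_j}$. By the AM--GM inequality, $\Delta=\sum w_jh_j-\phi\geq0$. Since $\sum w_j\sigma_j^2=\sum a_j^2$,
\begin{equation}\label{eq:dec}
\cN_r(S)=\sum_jw_j\sigma_j^rN_r(w_j)+rA_r\cD_r,\qquad \cD_r=\int\Delta(t)t^{-r-1}.
\end{equation}
We separate the central peak of $f_w$ from the others. Define $M_r$ and $L_r$ by
\[
\frac{2-r}{12}M_r(w)=A_r\int(G-g_w)t^{-r-1},\qquad L_r(w)=\int(f_w-g_w)t^{-r-1},
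\]
so that
\begin{equation}\label{eq:N}
\frac{N_r(w)-1}{r}=\frac{2-r}{12}M_r(w)-A_rL_r(w).
\end{equation}

\begin{lemma}\label{lm:chi}
For $z=-\log\cos\theta$, $0<\theta<\frac\pi2$, let $\chi(z)=2z/\theta^2$. Then $\chi(0)=1$, $\chi'(0)=\frac13$, $0\leq\chi''\leq\frac15$ and $\chi'\leq8/\pi^2$.
\end{lemma}
\begin{proof}
We have $z=\sum_{j\geq1}z_j\theta^{2j}$, with $z_1,\dots,z_4=\frac12,\frac1{12},\frac1{45},\frac{17}{2520}$. This gives the values at $0$. Moreover, $t_j:=jz_j=\sum_{k\geq1}(\frac{2}{(2k-1)\pi})^{2j}$, so the ratios $t_{j+1}/t_j=\frac13,\frac25,\dots$ increase to $4/\pi^2$. Differentiation gives
\[
\chi''=\frac{4(zP-2\theta)}{\theta^4\tan\theta},\qquad P=\frac{\theta}{\sin^2\theta}+3\cot\theta.
\]
By the series for the cotangent, $P-\frac4\theta+\frac{2\theta}3$ has nonnegative coefficients and starts at $\theta^5$. Evaluating it at $\frac\pi2$, we see that it is at most $0.0075\,\theta^5$. Comparing the coefficients of $\theta^{2j+3}$, it suffices to check for $j\geq1$ (with $z_0=0$) that
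\[
0\leq4z_{j+2}-\tfrac23z_{j+1}\leq\tfrac1{10}t_j-0.0075z_{j-1}.
\]
The first inequality follows from $t_{j+2}\geq t_{j+1}/3$. The second is checked directly for $j=1,2$. For $j\geq3$ it follows from $\frac{0.66}{j+2}-\frac{4}{15(j+1)}+\frac{0.019}{j-1}<0.1$. Finally, $\chi$ is convex and $\chi(z)/z\to8/\pi^2$.
\end{proof}

\begin{lemma}\label{lm:M}
We have $M_r(0)=0$ and $M_r'(0)=1$, and the following hold on $(0,\frac12]$.
\begin{enumerate}[(a)]
\item If $1\leq r<2$, then $M_r(w)\geq\frac{15}{16}w$ and $M_r''\leq0.9$.
\item If $2<r<4$, then $0\leq M_r''\leq1$, $\inf N_r>0$ and $M_r''\leq1.1\inf N_r$.
\item $M_r(xw)\geq x^{5/4}M_r(w)$ for $0<x<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\alpha=r/2$. The functions $G$ and $g_w$ take the value $e^{-v}$ at $\sqrt{2v}$ and $\sqrt{2v/\chi(vw)}$, respectively. Integrating over level sets, as in \cite{NP}, we get
\[
M_r(w)=\frac{3}{\alpha\Gamma(2-\alpha)}\int_0^\infty(\chi(vw)^\alpha-1)v^{-\alpha}e^{-v}\dd v.
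\]
Hence, if $Z$ has the gamma distribution with shape $3-\alpha$,
\begin{equation}\label{eq:M''}
M_r''(w)=3(2-\alpha)\E\, m(wZ),\qquad m=\chi^{\alpha-1}\chi''+(\alpha-1)\chi^{\alpha-2}\chi'^2.
\end{equation}
For $\alpha<1$ we have $m\leq\frac15$ and $\chi(z)^\alpha\geq1+\frac{\alpha z}3-\frac{\alpha(1-\alpha)z^2}{18}$. The latter yields $M_r(w)\geq w-w^2/8$, so (a) follows.

For $\alpha=1+\beta>1$, Lemma \ref{lm:chi} gives $\E\chi(wZ)^\beta\leq1+8\beta/\pi^2$. Therefore
\[
0\leq M_r''\leq3(1-\beta)(0.2+0.83\beta)\leq1.
\]
Thus $M_r\leq\frac58$, and \eqref{eq:N} gives $N_r\geq1-\frac5{24}\beta(1+\beta)$. Comparing the two quadratics proves (b).

For (c), note that $wM_r'-M_r\leq\frac12w^2\sup M_r''\leq\frac14M_r$.
\end{proof}

Let $\Theta_w$ have density proportional to $\cos^{1/w}$ on $[0,\frac\pi2]$. It increases stochastically with $w$. By periodicity,
\begin{equation}\label{eq:L}
L_r(w)=\sqrt{\tfrac\pi2}\,w^{\frac{r+1}2}F(w)\,\E H_r(\Theta_w),\qquad H_r(\theta)=\sum_{j\neq0}|\theta+j\pi|^{-r-1},
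\end{equation}
where
\[
F(w)=\sqrt{\frac{2}{\pi w}}\int_0^{\pi/2}\cos^{1/w}\theta\,\dd\theta=\exp\left(-\int_0^\infty\frac{\tanh(uw/2)}{2u}e^{-u}\dd u\right).
\]
The last equality is the standard integral formula for $\Gamma(x+\frac12)/(\sqrt x\,\Gamma(x))$ at $x=\frac1{2w}$. In particular, $F$ is log-convex, $F(0)=1$, $F(\frac12)=\frac{\sqrt\pi}2$ and $-\frac14\leq(\log F)'\leq0$.

Every $w\in(0,\frac12]$ lies in an interval $[w_-,w_+]=[\frac1{n+2},\frac1n]$ with $n$ even. We write $\rho=(w-w_-)(w_+-w)$. A bar over a function of $w$ denotes the value at $w$ of its affine interpolant at $w_\pm$.

\begin{lemma}\label{lm:L}
\begin{enumerate}[(a)]
\item $L_r$ increases, and $L_r(w)/w\leq e^{1/8}L_r(w')/w'$ for $w\leq w'$.
\item $\E H_r(\Theta_w)\leq0.365\,\pi^{1-r}$.
\item $L_r(w)-\bar L_r\leq0.267\rho L_r(w)/w$, and $L_r$ is convex if $r>2$.
\item $N_r\geq\frac78$ if $r<2$, and $N_r\leq1.001$ if $r>2$.
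\end{enumerate}
\end{lemma}
\begin{proof}
The function $H_r$ increases on $[0,\frac\pi2]$, so \eqref{eq:L} gives (a). For the same reason, we may take $w=\frac12$ in (b). The left hand side then equals $\frac4\pi\int_{\pi/2}^\infty\theta^{-r-1}\cos^2\theta\,\dd\theta$, which is log-convex in $r$. At $r=1$ it is $\frac4\pi(\mathrm{Si}(\pi)-\frac\pi2)<0.358$. At $r=4$ it is $\frac4{3\pi}(\pi^{-2}-\mathrm{Ci}(\pi))<0.364\pi^{-3}$.

For (c), note that $H_r$ is a power series with nonnegative coefficients in $\theta^2$, hence also in $\sin^2\theta$. By the beta integral, $L_r$ is a nonnegative combination of
\[
T_j(w)=w^kF(w)\prod_{i=1}^j\frac{w}{1+2iw},\qquad j\geq0,\quad k=\frac{r+1}2.
\]
For $j\geq1$, let $u_i=1/(1+2iw)$ and $U=\sum_{i\leq j}u_i\geq u_1\geq\frac12$. The properties of $F$ give
\[
w^2T_j''/T_j\geq(k+U)(k+U-\tfrac54)-U+\textstyle\sum u_i^2\geq U^2-U/4\geq0.
\]
For $j=0$ they give $w^2T_0''/T_0\geq k(k-1-w/2)$, which is nonnegative for $r>2$. In general, for $w'\in[w_-,w_+]$,
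\[
-T_0''(w')\leq\tfrac12k2^{k-1}\big(1-4(k-1)\big)_+e^{1/16}\,T_0(w)/w\leq0.533\,T_0(w)/w.
\]
This proves (c).

For $r<2$, part (b) and the bounds on $c_r$ give
\begin{equation}\label{eq:AL}
A_rL_r(w)\leq0.365(2-r)wF(w)(0.46\sqrt w)^{r-1}.
\end{equation}
Since $r(0.46\sqrt w)^{r-1}\leq1$, we get $N_r(w)\geq1-w(0.365F(w)-\frac5{64})$. This is smallest at $w=\frac12$, where it exceeds $\frac78$. For $r>2$ we similarly get $|A_r|L_r(w)\leq1.1\cdot4^{2-r}\cdot\frac{r-2}{12}w$. Hence $N_r-1\leq\frac{r(r-2)}{24}(1.1\cdot4^{2-r}-1)_+<0.001$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for $1\leq q<2<p<4$}

Let $C=C^*_{p,q}$ and $K=C\gamma_q/\gamma_p\geq1$. Our goal is
\begin{equation}\label{eq:goal}
\cN_p(S)^{1/p}\leq K\cN_q(S)^{1/q}.
\end{equation}
We first bound the amount by which a walk of fractional length can violate it. Let
\[
R(w)=\log_+\frac{N_p(w)^{1/p}}{KN_q(w)^{1/q}},\qquad\Lambda(w)=A_qL_q(w)+|A_p|L_p(w).
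\]

\begin{lemma}\label{lm:round}
We have $R(w)\leq0.055\Lambda(w)$ for $\frac14<w\leq\frac12$, and
\[
R(w)\leq\min\{0.065w^2,\ 0.0024\}\,\Lambda(w)/w\qquad\text{for }w\leq\tfrac14.
\]
\end{lemma}
\begin{proof}
Suppose $R(w)>0$. Then $N_q(w)<N_p(w)^{q/p}\leq1+\frac qp(N_p(w)-1)$, so \eqref{eq:N} and Lemma \ref{lm:M} give
\begin{equation}\label{eq:Lam}
\Lambda(w)\geq\tfrac5{64}(p-q)w.
\end{equation}
By the definition of $K$, the two intervals $[N_p(w_\pm)^{1/p},KN_q(w_\pm)^{1/q}]$ are nonempty. Choose points $x_\pm$ in them minimising $\delta=|\log(x_+/x_-)|$. If $X$ takes only the values $x_\pm$, the second derivative of $\log\E X^r$ is at most $\delta^2/4$. Therefore $\|X\|_p\leq e^{(p-q)\delta^2/8}\|X\|_q$, and so
\[
\bar N_p^{1/p}\leq e^{(p-q)\delta^2/8}K\bar N_q^{1/q}.
\]
By Lemmas \ref{lm:M} and \ref{lm:L},
\begin{align*}
\tfrac1p\log\big(N_p(w)/\bar N_p\big)&\leq0.55\rho\,\tfrac{p-2}{12},\\
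\tfrac1q\log\big(\bar N_q/N_q(w)\big)&\leq\tfrac87\rho\big(0.45\,\tfrac{2-q}{12}+0.267A_qL_q(w)/w\big).
\end{align*}
Together with \eqref{eq:Lam}, these yield $R(w)\leq(1.6\delta^2+0.9\rho)\Lambda(w)/w$.

If $n=2$, the right endpoints of the intervals and \eqref{eq:S4} give $\delta\leq\log\frac{3}{2\sqrt2}<0.0589$. It remains to note that $0.0056+0.9(w-\frac14)(\frac12-w)\leq0.055w$.

If $n\geq4$, then on $[w_-,w_+]$ we have $M_p',M_q'\leq\frac54$ and $N_p,N_q\geq\frac{13}{16}$. Since $L_p$ and $L_q$ increase, both $-\frac1p(\log N_p)'$ and $\frac1q(\log N_q)'$ are at most $0.26$ there. Compare the left endpoints if the interval at $w_-$ lies above the one at $w_+$, and the right endpoints if it lies below. This gives $\delta\leq0.26(w_+-w_-)$. We conclude using $w_+-w_-\leq\min\{\frac w2,\frac1{12}\}$ and $\rho\leq\min\{\frac{w^2}{24},\frac1{576}\}$.
\end{proof}

Next we deal with sums whose characteristic function has a high second peak.

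\begin{lemma}\label{lm:local}
Suppose that $a_1^2\leq\frac59\sum a_j^2$ and $\phi(t_0)>\frac13$ for some $t_0$ with $\frac\pi2\leq a_1t_0\leq\frac{3\pi}2$. Then \eqref{eq:goal} holds.
\end{lemma}
\begin{proof}
Normalise so that $\sum a_j^2=1$.

\emph{Step 1: the coefficients.} Let $n$ be the number of $j$ with $a_jt_0>\frac\pi2$. Since $\phi(t_0)>0$, it is even and positive. Put $\theta_j=a_jt_0-\pi\1_{j\leq n}$. Then $\prod\cos\theta_j>\frac13$, so $\sum\theta_j^2\leq2\log3$. Minimising the left hand side over $t_0$ gives
\[
n-\Big(\sum_{j\leq n}a_j\Big)^2\leq\frac{2\log3}{\pi^2}<0.2227.
\]
Let $\tau=\sum_{j>n}a_j^2$, $b^2=(1-\tau)/n$ and $u_j=a_j/b$. Define
\[
\bar u=\frac1n\sum_{j\leq n}u_j,\qquad D^2=\sum_{j\leq n}(u_j-\bar u)^2,\qquad Q=\sum_{j\leq n}(u_j^2-1)^2,\qquad v=\sum_{j>n}u_j^2.
\]
Then $\bar u^2=1-D^2/n$, and our inequality reads $n\tau+(1-\tau)D^2\leq0.2227$. Consequently,
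\[
\tau\leq0.112,\qquad D^2\leq0.2227,\qquad v\leq0.251.
\]
Also $u_1<3u_n$, because $u_1-u_n\leq\sqrt2D$ and $u_n\geq\bar u-D$.

If there is an $(n+1)$st coefficient, then $\theta_{n+1}\leq\arccos\frac13$. By log-concavity of the cosine, $|\theta_n|+\theta_{n+1}\leq2\arccos\frac1{\sqrt3}=\pi-\arccos\frac13$. Adding these gives $2\theta_{n+1}\leq\pi-|\theta_n|$, so $u_{n+1}\leq u_n/2$.

\emph{Step 2: the characteristic function.} Let $\tilde\phi(t)=\prod_j\cos(u_jt)$, $\phi_1(t)=\prod_{j>n}\cos(u_jt)$ and
\[
\phi_0(t)=e^{-vt^2/2}\cos^nt\,\1_{t\leq\pi/2},\qquad T=\frac{\pi}{2u_2},\qquad u_*=\frac{u_{n-1}+u_n}2.
\]
For $t\leq T$ we have
\begin{equation}\label{eq:low}
\tilde\phi(t)\leq\phi_0(t)e^{-Qt^4/12}.
\end{equation}
If $u_1t\leq\frac\pi2$, this follows from the series for $\log\cos$, and otherwise $\tilde\phi(t)\leq0$. For $t>T$,
\begin{equation}\label{eq:high}
\tilde\phi(t)\leq\frac{|\phi_1(t)|}n\sum_{j\leq n}\cos^n(u_jt)\1_{u_jt>\frac\pi2}+\frac{n-2}ne^{-vt^2/2}\cos^n(u_*t)\1_{u_*t\leq\frac\pi2}.
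\end{equation}
To see this, let $k\leq n-2$ be the number of $j\leq n$ with $u_jt\leq\frac\pi2$. If $k=0$, use the AM--GM inequality. If $k=1$, then $\tilde\phi(t)\leq0$, as $u_1<3u_n$. If $k\geq2$, first bound the product of these $k$ cosines by $\cos^k(u_*t)$, and then use the AM--GM inequality.

Suppose $j\leq n$ and $u_jt=\pi\pm x$ with $0\leq x\leq\frac\pi2$. For $0\leq c\leq\frac12$ we have $|\cos(c(\pi\pm x))|\leq\cos(c(\pi-x))$. Since $a_j^2\leq\frac59$, this gives $|\phi_1(t)|\leq e^{-0.9\tau(\pi-x)^2}$. Put $\ell_r=\int_{\pi/2}^\infty t^{-r-1}\cos^nt\,\dd t$. By Lemma \ref{lm:L}(b), the integral of the first term of \eqref{eq:high} against $t^{-r-1}$ is at most $(1-\kappa)\ell_r\cdot\frac1n\sum_{j\leq n}u_j^r$, where
\[
\kappa=\frac{2}{0.365\pi^2}\,\E\big(1-e^{-0.9\tau Y}\big),\qquad Y=(\pi-\Theta_{1/2})^2.
\]
Here $\frac{\pi^2}4\leq Y\leq\pi^2$ and $\E Y>7.257$. At $\tau=0.112$, bounding the concave function of $Y$ by its chord gives $\kappa>0.269$. By concavity in $\tau$, we have $\kappa\geq2.37\tau$.

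We now need a numerical estimate, whose proof is postponed. Let
\[
\Sigma_r=\int\phi_0(1-e^{-Qt^4/12})t^{-r-1},\qquad I_r=\frac{n-2}n\int_T^{\pi/(2u_*)}e^{-vt^2/2}\frac{\cos^n(u_*t)}{t^{r+1}}\dd t.
\]

\textbf{Claim 1.} For $1\leq r<4$, we have $I_r+\ell_r\big(\frac1n\sum_{j\leq n}u_j^r-1\big)_+\leq\Sigma_r$.

With \eqref{eq:low} and \eqref{eq:high}, it gives $\int(\tilde\phi-\phi_0)t^{-r-1}\leq(1-2.37\tau)\ell_r$.

\emph{Step 3: the moments.} We have $\phi_0(bt)=g_{b^2}(t)^{1-\tau}G(t)^\tau\leq(1-\tau)g_{b^2}(t)+\tau G(t)$ and $b^r\ell_r=(1-\tau)^{r/2}L_r(\frac1n)$. Thus, by Lemma \ref{lm:M}(c),
\[
\int(G-\phi)t^{-r-1}\geq\lambda\int(G-g_{1/n})t^{-r-1}-\lambda'L_r(\tfrac1n),
\]
where $\lambda=(1-\tau)^{9/4}$ and
\[
\lambda'=(1-\tfrac\tau2)(1-2.37\tau)\leq1-2.73\tau\leq\lambda-0.21(1-\lambda).
\]
Define $x$ by $x^{-q}=\min\{1,N_q(\frac1n)\}$. By \eqref{eq:Haa} and the definition of $K$, we have $1\leq x\leq2/\sqrt\pi$ and $N_p(\frac1n)\leq(K/x)^p$. By \eqref{eq:N}, $qA_qL_q(\frac1n)\geq1-x^{-q}$. Taking $r=p$ and $r=q$, we obtain
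\begin{align*}
\cN_p(S)&\leq(K/x)^p\big(1+(1-\lambda)(x^p-1)\big),\\
\cN_q(S)&\geq x^{-q}\big(1+1.21(1-\lambda)(x^q-1)\big).
\end{align*}
Since $\frac{x^p-1}p\leq\frac{x^4-1}4\leq1.21(x-1)\leq1.21\frac{x^q-1}q$, Bernoulli's inequality gives \eqref{eq:goal}.
\end{proof}

We now choose the weights. Let $a(w)=\sqrt w\,N_p(w)^{-1/p}$. The function
\[
a(1/s)^{-p}=p|A_p|\int\big(|\cos t|^s-1+st^2/2\big)t^{-p-1}
\]
extends to a convex function of $s\geq0$ that vanishes at $0$ and is positive for $s\geq2$. So $a$ is continuous and strictly increasing, with $a(0+)=0$. Moreover, $a(\frac1n)=\gamma_p/\|S_n\|_p$ for even $n$. Hence $a(\frac14)\geq\frac23a(\frac12)$ by \eqref{eq:S4}, and $a(\frac12)^2\leq\sqrt{3/8}$ by log-convexity in $1/p$.

Scale $S$ so that $a_1=a(\frac12)$, and define $w_j$ by $a(w_j)=a_j$.

\emph{Case 1: $\sum w_j\geq1$.} Scaling $S$ down, we may assume that $\sum w_j=1$. In \eqref{eq:dec} we then have $\sigma_j^pN_p(w_j)=1$. Therefore
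\[
\cN_p(S)^{q/p}\leq1-q|A_p|\cD_p,\qquad K^q\cN_q(S)\geq1-q\sum w_jR(w_j)+qA_q\cD_q,
\]
and it suffices to show that
\begin{equation}\label{eq:pay}
A_q\cD_q+|A_p|\cD_p\geq\sum w_jR(w_j).
\end{equation}
By Lemma \ref{lm:L}(d), $\sigma_j^r\geq1/1.001$ for $r\leq p$. In particular, $\sum_{j\geq2}a_j^2\geq0.499$, so $a_1^2\leq\frac59\sum a_j^2$. By Lemma \ref{lm:local}, we may assume that $\phi\leq\frac13$ on $B_1=[\frac{\pi}{2a_1},\frac{3\pi}{2a_1}]$.

For any $k_j\in(0,1]$, the AM--GM inequality gives $\sum w_jk_jh_j\geq|\phi|\prod k_j^{w_j}$. So on $B_1$,
\[
\Delta\geq\sum_j\Big(w_j(1-k_j)h_j-\tfrac13(1-k_j^{w_j})\Big).
\]
The inequality $\frac13(1-k^w)\leq\frac12w(1-k)$ holds for $k=0.42$ and all $w>0$, and for $k=0.3$ and $w\geq\frac14$. We use these values where $h_j>\frac12$, and $k_j=1$ elsewhere. This gives
\[
\Delta\geq\sum_j\beta_jw_j(h_j-\tfrac12)_+\quad\text{on }B_1,\qquad\beta_j=\begin{cases}0.7,&w_j>\frac14,\\0.58,&w_j\leq\frac14.\end{cases}
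\]
The variable $V=-\frac1w\log\cos\Theta_w$ has density proportional to $e^{-v}(e^{2vw}-1)^{-1/2}$, so it is stochastically smaller than $g^2/2$. Hence
\[
\E(1-e^V/2)_+\geq\E(1-e^{g^2/2}/2)_+>0.291.
\]
By \eqref{eq:L} and Lemma \ref{lm:L}(b), for $r=p,q$,
\begin{equation}\label{eq:half}
\int_{\pi/(2a_j)}^{\pi/a_j}(h_j-\tfrac12)_+t^{-r-1}\dd t\geq\frac{0.291\sigma_j^r}{0.365\pi^2}L_r(w_j)\geq0.08L_r(w_j).
\end{equation}
For $j=1$, convexity of $t^{-r-1}$ gives twice this bound for the integral over $B_1$.

If $j\geq2$ and $w_j>\frac14$, then $a_j\geq\frac23a_1$, so the interval in \eqref{eq:half} lies in $B_1$. Such an index contributes at least $0.056w_j\Lambda(w_j)\geq w_jR(w_j)$ to the left hand side of \eqref{eq:pay}.

The index $1$ covers all the remaining terms, by Lemmas \ref{lm:round} and \ref{lm:L}(a). We count in units of $w_1\Lambda(w_1)$. If $w_1\leq\frac14$, it contributes at least $0.092$, while $\sum w_jR(w_j)$ is at most $0.065e^{1/8}<0.074$. If $w_1>\frac14$, it contributes at least $0.112$, while $w_1R(w_1)$ and the terms with $w_j\leq\frac14$ add up to at most $0.055+16\cdot0.0024e^{1/8}<0.1$. This proves \eqref{eq:pay}.

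\emph{Case 2: $\sum w_j<1$.} Write $S=a\e_1+X$ with $a=a_1$, and let $b=\|X\|_2$. Let $\phi_X$ be the characteristic function of $X$, and $X'$ an independent copy of $X$. Then
\begin{equation}\label{eq:double}
\cN_r(S)=\tfrac12\cN_r(aS_2)+\tfrac12\cN_r(X+X')+rA_r\cD_r,
\end{equation}
where now $\Delta(t)=\frac12(\phi_X(t)-\cos at)^2$. Write $\mu_r(a,b)=(\frac{a^r+b^r}2)^{1/r}$.

\textbf{Claim 2.} If $b\leq a$, then $r\gamma_r^r|A_r|\cD_r\geq\|S_2\|_r^r\,|\mu_r(a,b)^r-\mu_2(a,b)^r|$.

We may assume $X\neq0$. The sum $X+X'$ falls under Case 1, because its largest coefficient is repeated. Its weights add up to less than $1$, so it has to be scaled up to reach the normalisation of Case 1, in which $\cN_p\leq1$. Hence $\|X+X'\|_p\leq\gamma_p=\|aS_2\|_p=:A$. Let
\[
B_0=\min\{a,b\}\|S_2\|_p,\qquad B=\max\{B_0,\|X+X'\|_p\}\leq A.
\]
By Case 1 and \eqref{eq:Haa}, $B\leq C\|X+X'\|_q$. The function $|\mu_r(A,\cdot)^r-\mu_2(A,\cdot)^r|$ decreases on $[0,A]$. So \eqref{eq:double} and Claim 2 (or just $\cD_r\geq0$, if $b>a$) give
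\[
\|S\|_p\leq\mu_2(A,B)\leq C\|S\|_q.
\]
It remains to prove the two claims.

\begin{proof}[Proof of Claim 1]
Let $m_n=\int_0^{\pi/2}t^2\cos^nt\,\dd t$. This sequence is log-convex, with $m_4=0.11631\ldots$ and $m_6=0.06966\ldots$. The probability density proportional to $t^2\cos^nt$ is stochastically dominated by the one proportional to $t^2e^{-nt^2/2}$. So its second and fourth moments are at most $3/n$ and $15/n^2$. Using $1-e^{-x}\geq xe^{-x/2}$ and Jensen's inequality,
\[
\Sigma_r\geq\Sigma_r':=\frac{Qm_n}{12}\exp\Big(-\frac{3v}{2n}-\frac{5Q}{8n^2}\Big)\Big(\frac n3\Big)^{\frac{r-1}2}.
\]
Here $Q\leq\sum_{j\leq n}(u_j^2-\bar u^2)^2\leq(2+D)^2D^2\leq1.361$. With $e_j=u_j-\bar u$, the Cauchy--Schwarz inequality gives $D\sqrt Q\geq2\bar uD^2+\sum_{j\leq n}e_j^3$. The last sum is at least $-D^3$. For $n=4$ it equals $3(e_1+e_2)(e_1+e_3)(e_1+e_4)\geq-D^3/\sqrt3$. Hence $Q\geq2.79D^2$ for $n=4$, and $Q\geq2.22D^2$ for $n\geq6$. It follows that
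\begin{equation}\label{eq:Sig}
e^{3v/(2n)}\Sigma_1'\geq\begin{cases}0.0256D^2,&n=4,\\0.0125\cdot0.59^{(n-6)/2}D^2,&n\geq6.\end{cases}
\end{equation}

We turn to $I_r$, which vanishes for $n=2$. Let $n\geq4$. Since $u_2\leq1+D/\sqrt2$, we have $T>1.17$, so $e^{-vt^2/2}\leq e^{-3v/(2n)}$ in $I_r$. For $k=4,6$, the function $(\frac{\sin x}x)^k(\frac\pi2-x)^{-2}$ increases on $[0,0.63]$. Thus, if $u'\leq u_*$, $u''\geq u_2$ and $x=\frac\pi2(1-u'/u'')\leq0.63$, then
\begin{equation}\label{eq:leak}
e^{3v/(2n)}I_1\leq\frac{n-2}{n}\cdot\frac{u'\,x\sin^nx}{(\min\{n,6\}+1)(\frac\pi2-x)^2}.
\end{equation}
For $n=4$, take $u'=\bar u-D/2$ and $u''=\bar u+D/2$, so that $x\leq0.614$.

For $n\geq6$, take $u'=u_*\leq1$ and $u''=\max\{u_2,\bar u\}$. The point $(u',u'')$ lies within $D/\sqrt2$ of $(\bar u,\bar u)$. So $x\leq\frac{\pi\tan\varphi}{1+\tan\varphi}\leq0.624$, where $\sin\varphi=\frac{D}{2\bar u}$.

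In both cases the resulting bound \eqref{eq:leak}, divided by $D^2$, increases with $D$. Evaluating at $D^2=0.2227$, we get
\[
e^{3v/(2n)}I_1\leq\begin{cases}0.0244D^2,&n=4,\\0.0178\cdot\frac{n-2}n\cdot0.342^{(n-6)/2}D^2,&n\geq6.\end{cases}
\]
Comparing with \eqref{eq:Sig}, $I_1\leq0.96\Sigma_1'$. Moreover, $I_r\leq T^{1-r}I_1$ and $T\sqrt{n/3}\geq1.5$ (for $n=4$ we have $T\geq1.3$). Therefore $I_r\leq0.96\cdot1.5^{1-r}\Sigma_r'$. This proves the claim for $r\leq2$, where its second term vanishes.

For $r>2$ we have $I_r\leq0.64\Sigma_r'$. The inequality $y^\alpha\leq1+\alpha(y-1)+(\alpha-1)(y-1)^2$, valid for $1\leq\alpha\leq2$, bounds the second term by $\frac{r-2}{2n}Q\ell_r$. Let $s=\pi\sqrt{n/3}$ and note that $(r-2)s^{1-r}\leq1/(es\log s)$. By Lemma \ref{lm:L}(b), the second term is at most $\Sigma_r'$ times
\[
\frac{6\cdot0.365}{n\E\Theta_{1/n}^2}\cdot\frac{\exp(\frac{3v}{2n}+\frac{5Q}{8n^2})}{es\log s}.
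\]
Integration by parts gives $n\E\Theta_{1/n}^2=\frac n2\sum_{k>n/2}k^{-2}$. This is at least $0.644$ for $n=2$ and at least $0.75$ for $n\geq4$. So the displayed factor is below $0.78$ for $n=2$ and below $0.27$ for $n\geq4$.
\end{proof}

\begin{proof}[Proof of Claim 2]
Put $u=\frac{a+b}2$ and $\eta=\frac{a-b}{a+b}$. The function $\cos\min\{\sqrt x,\pi\}$ is convex, so Jensen's inequality gives $\phi_X(t)\geq\cos bt$ for $bt\leq\pi$. Hence, for $ut\leq\pi$,
\begin{equation}\label{eq:Dlow}
\Delta(t)\geq2\sin^2(ut)\sin^2(\eta ut)+\tfrac12(\phi_X(t)-\cos bt)^2\geq2\eta^2\sin^4(ut).
\end{equation}
We have $\int_0^\infty x^{-2}\sin^4x\,\dd x=\frac\pi4$ and $\int_\pi^\infty x^{-2}\sin^4x\,\dd x<0.115$. So for every $r\geq1$, the interval $[0,\pi]$ carries at least $0.85$ of the integral of $x^{-r-1}\sin^4x$. The whole integral is given by \eqref{eq:double} with $X=0$, and we obtain
\[
r\gamma_r^r|A_r|\cD_r\geq0.85\,\eta^2(2u)^r|2^{r-2}-1|.
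\]
It thus suffices to show that $\Xi=\frac12(1+\eta)^r+\frac12(1-\eta)^r-(1+\eta^2)^{r/2}$ satisfies $|\Xi|\leq1.7|2^{r-2}-1|\eta^2$.

For $r\leq3$, the signs of the binomial coefficients and Bernoulli's inequality give $|\Xi|\leq\frac r2|r-2|\eta^2$. For $r>3$, we use
\begin{align*}
\tfrac12(1+\eta)^r+\tfrac12(1-\eta)^r&\leq1+\tbinom r2\eta^2+\big(2^{r-1}-1-\tbinom r2\big)\eta^4,\\
(1+\eta^2)^{r/2}&\geq1+\tfrac r2\eta^2+\big(2^{r/2}-1-\tfrac r2\big)\eta^4,
\end{align*}
and get $\Xi/\eta^2\leq\max\{\frac r2(r-2),2^{r-1}-2^{r/2}\}$. The second quantity is at most $\frac43(2^{r-2}-1)$. Finally, for $x=r-2\geq-1$, the tangent to $2^{x/2}$ at $x=1$ gives
\[
1.7\,\frac{2^x-1}x\geq1.7\cdot2^{x/2}\log2\geq1+\frac x2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for $p<2$}

If $q\leq p_0$, then \eqref{eq:Haa} and Lemma \ref{lm:interp} give the constant $2^{1/q-1/p}$. So let $p_0<q<p<2$ and $\sum a_j^2=1$. If $a_1^4\geq\frac12$, then $\E S^4=3-2\sum a_j^4\leq2$, and Lemma \ref{lm:interp} applies again. Assume therefore that $a_1^4<\frac12$.

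For $r\in[p_0,2)$, let $e(r)=\frac1r(\cN_r(S)-1)$ and $e_*(r)=\frac1r(N_r(\frac12)-1)$. On this interval, $N_r(\frac12)=\Gamma(\frac32)/\Gamma(\frac{r+1}2)$ lies in $[1,1.0008]$, and its derivative is at most $0.019$ in absolute value. Thus $0\leq e_*\leq0.0005$ and $|e_*'|\leq0.011$.

\textbf{Claim 3.} There is $\lambda\in[0,1]$ such that $e'\leq\lambda e_*'-10^{-6}\lambda(1-\lambda)$ on $[p_0,2)$.

Granting this, let $K_0=\max\{1,2^{1/q-1/p}\gamma_q/\gamma_p\}$ and
\[
\Phi(u)=\frac{K_0^p-1}pe^{pu}+\Phi_0(u),\qquad\Phi_0(u)=\int_0^u(e^{px}-e^{qx})\dd x.
\]
Write $\cN_q(S)=e^{qu}$ and $N_q(\frac12)=e^{qu_*}$, so that $0\leq u_*\leq0.0005$. The desired bound $\cN_p(S)^{1/p}\leq K_0e^u$ is equivalent to $e(p)-e(q)\leq\Phi(u)$. By the choice of $K_0$, we have $e_*(p)-e_*(q)\leq\Phi(u_*)$.

Integrating Claim 3 over $[q,2]$ gives $e(q)\geq\lambda e_*(q)$, so $u\geq\lambda u_*$. Since $pu_*\leq1$,
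\[
e^{p\lambda u_*}\geq\lambda e^{pu_*},\qquad\Phi_0(\lambda u_*)\geq\lambda^3\Phi_0(u_*),\qquad\Phi_0(u_*)\leq(p-q)u_*^2.
\]
As $\Phi$ increases on $[0,\infty)$, we conclude that
\[
\Phi(u)\geq\lambda\Phi(u_*)-2\lambda(1-\lambda)(p-q)u_*^2\geq e(p)-e(q).
\]
The last step is Claim 3 integrated over $[q,p]$.

\begin{proof}[Proof of Claim 3]
Let $x=2-r\leq0.16$ and
\[
\omega(t)=-\partial_r(A_rt^{-r-1})=(-A_r'+A_r\log t)t^{-r-1}.
\]
The bounds on $c_r$ give $-A_r'\geq0.96$ and $0.98x\leq A_r\leq x$. We have $e'=\int(\phi-G)\omega$. We first establish two facts.

\emph{(i) The function $I(w)=\frac1w\int(f_w-G)\omega$ satisfies $I'\geq0.006$ on $(0,\frac12]$.} As in \eqref{eq:L},
\[
I(w)=\sqrt{\frac\pi2}\,\frac{F(w)}w\,\E\sum_{j\neq0}\omega\Big(\frac{|\Theta_w+j\pi|}{\sqrt w}\Big)+\frac{\partial_r\big((2-r)M_r(w)\big)}{12w}.
\]
For $t\geq\pi/\sqrt2$, the function $\omega$ is positive and convex, and
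\[
t^{r+1}\big(-\tfrac12t\omega'-\tfrac98\omega\big)\geq(\tfrac38-\tfrac x2)(0.96+0.77x)-\tfrac x2\geq0.36-0.76x.
\]
By convexity, the dependence of the law of $\Theta_w$ on $w$ only increases the first term of $I$. Using $w(\log F)'\geq-\frac18$ and Jensen's inequality, the derivative of this term is at least
\[
\frac{\zeta(3)}{\pi^2}(0.36-0.76x)(\pi\sqrt2)^x\geq0.0365.
\]
For the second term, use \eqref{eq:M''} with $\alpha\geq0.92$. We have $-0.053\leq m\leq0.2$, $\partial_\alpha m\geq-0.02$ and $\Var(\log Z)\leq\psi'(2)$. So $|\mathrm{Cov}(m(wZ),\log Z)|\leq0.102$, $M_r''\leq0.648$ and
\[
-\partial_rM_r''\leq\tfrac12\big(0.6+3.24(0.02+0.102)\big)\leq0.5.
\]
Hence the derivative of the second term is at least $-(0.648+0.08)/24>-0.0304$.

\emph{(ii) If $\Delta\geq0$ and $\Delta(t)\leq\frac94(t/t')^4\Delta(t')$ for $t\leq t'\leq1$, then $\int\Delta\omega\geq0.8\,\cD_r$.} Indeed, the probability measure $\Delta(t)t^{-r-1}\dd t/\cD_r$ gives $[0,y]$ mass at most $\frac94y^2$ for $y\leq1$. So the mean of $\log(1/t)$ is at most $\log\frac32+\frac12<0.91$, and $0.96-0.16\cdot0.91>0.8$.

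\emph{Case 1: $a_1^2\leq\frac12$.} Take $w_j=a_j^2$ in \eqref{eq:dec}. Let $W=w_j$ with probability $w_j$, and let $\Psi(t)=-\log f_W(t)$. For $t\leq1$, we have $f_W(t)\geq\cos^2(1/\sqrt2)>0.57$, so Taylor's formula gives
\[
0.57\Var\Psi(t)\leq2\Delta(t)\leq\Var\Psi(t).
\]
By the series for $\log\cos$, the function $t^{-8}\Var\Psi(t)$ increases from $\frac1{144}\Var W$. Thus (ii) applies, and $\int\Delta\omega\geq2\cdot10^{-4}\Var W$. Let $\lambda=2\E W$. Since $e_*'=\frac12I(\frac12)$, fact (i) gives
\begin{equation}\label{eq:e'}
\begin{split}
e'=\E\,WI(W)-\int\Delta\omega&\leq\lambda e_*'-0.006\,\E W(\tfrac12-W)-2\cdot10^{-4}\Var W\\
&\leq\lambda e_*'-5\cdot10^{-5}\lambda(1-\lambda).
\end{split}
\end{equation}

\emph{Case 2: $\frac12<a_1^2<2^{-1/2}$.} We use \eqref{eq:double} and the notation of Claim 2 and its proof. Here $\eta<0.217$, $0.691<u<0.708$ and $b^2>0.29$. Let
\[
\xi=a^2-b^2\leq\min\{2\eta,\sqrt2-1\},\qquad\sigma=\sqrt2\,b=\sqrt{1-\xi},\qquad\kappa=b^{-4}\sum_{j\geq2}a_j^4.
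\]
The function $\log\phi_X(t)-\log\cos at$ has nonnegative Taylor coefficients, and $\cos a>\frac23$. So (ii) applies. Similarly, $\phi_X(t)-\cos bt\geq\frac1{12}(1-\kappa)(bt)^4\cos bt$ for $bt\leq\frac\pi2$. Also $\sin^2(\eta y)\geq0.854\eta^2y^2$ for $y\leq\pi$. We integrate the first bound in \eqref{eq:Dlow} over $t\geq1$, where $t^{-r-1}\geq t^{-3}$, and get
\begin{align*}
\int\Delta\omega&\geq0.8\Big(1.708\,\eta^2u^2\int_u^\pi\frac{\sin^2y}y\dd y+\frac{(1-\kappa)^2b^2}{288}\int_b^{\pi/2}y^5\cos^2y\,\dd y\Big)\\
&\geq0.64\eta^2+10^{-4}(1-\kappa)^2.
\end{align*}
(The two integrals exceed $0.988$ and $0.18$.)

Let $\tilde e$ be the function $e$ for the sum $(X+X')/\sigma$. It satisfies \eqref{eq:e'} with $\lambda=\kappa$, and hence $\tilde e\geq\kappa e_*$. By \eqref{eq:double},
\[
e=e_*-N_r(\tfrac12)P+\tfrac12\sigma^r(\tilde e-e_*)+A_r\cD_r,
\]
where, with $\alpha=r/2$,
\[
P=\frac{2-(1+\xi)^\alpha-(1-\xi)^\alpha}{2r}=\frac12\sum_{j\geq1}\frac{(1-\alpha)\cdots(2j-1-\alpha)}{(2j)!}\xi^{2j}.
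\]
The derivative in $\alpha$ of each fraction in the sum lies in $[-\frac12,0]$. Hence
\[
0\leq-P'\leq\frac{\xi^2}{8(1-\xi^2)}\leq0.604\eta^2.
\]
Since $P$ vanishes at $r=2$, it follows that $-(N_r(\frac12)P)'\leq0.61\eta^2$.

Take $\lambda=1-(1-\kappa)b^2$. Differentiating the formula for $e$ yields
\begin{align*}
e'-\lambda e_*'\leq{}&-0.03\eta^2-10^{-4}(1-\kappa)^2-10^{-5}\kappa(1-\kappa)\\
&+\tfrac12(1-\kappa)\big|(\sigma^r-\sigma^2)e_*'+\sigma^re_*\log\sigma\big|.
\end{align*}
We have $\sigma^r-\sigma^2\leq x\sigma^r|\log\sigma|$ and $\sigma^r|\log\sigma|\leq1-\sigma\leq2\eta$. So the last term is at most
\[
0.0023\eta(1-\kappa)\leq0.03\eta^2+5\cdot10^{-5}(1-\kappa)^2.
\]
Therefore $e'-\lambda e_*'\leq-10^{-5}(1-\kappa)$, which suffices.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} in the remaining cases}

If $p=2$ or $q=2$, the theorem is \eqref{eq:Haa}. For $p=4$ and $1\leq q<2$, let $p\uparrow4$ in $\|S\|_p\leq C^*_{p,q}\|S\|_q\leq C^*_{4,q}\|S\|_q$.

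For even $n$ and $w=1/n$, we have $N_1(w)=F(w)\geq e^{-w/4}$. Hence, for $n\geq4$,
\[
\frac{\|S_n\|_4^4}{\|S_n\|_1^4}\leq\frac{\pi^2}4(3-2w)e^w\leq\frac{5\pi^2}8e^{1/4}<8.
\]
Thus $C_{4,1}=C^*_{4,1}=2^{3/4}$. Lemma \ref{lm:interp} now gives $C_{p,q}=2^{1/q-1/p}$ for all $q\leq1$ and $q<p\leq4$.\hfill$\square$

\subsection{Proof of Corollary \ref{cor:all-p}}

The case $q=2$ is \eqref{eq:Haa}. Let $\frac65\leq q<2$ and $w=1/n$ with $n$ even. By \eqref{eq:N} and \eqref{eq:AL},
\[
\frac{1-N_q(w)}q\leq\frac45w\Big(0.365F(w)(0.46\sqrt w)^{1/5}-\frac5{64}\Big)_+\leq\frac w6.
\]
Here we used $F(\frac12)=\frac{\sqrt\pi}2$ for $n=2$, and $F\leq1$ for $n\geq4$. It follows that $N_q(w)\geq(1-\frac23w)^{q/4}$, that is, $\|S_n\|_q/\gamma_q\geq\|S_n\|_4/\gamma_4$. By Theorem \ref{thm:main}, $C_{4,q}=\gamma_4/\gamma_q$. For $p\geq4$, \eqref{eq:BMNO} then gives
\[
C_{p,q}\leq C_{p,4}C_{4,q}=\gamma_p/\gamma_q\leq C^*_{p,q}\leq C_{p,q}.\tag*{$\square$}
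\]

\subsection{Proof of Corollary \ref{cor:vec}}

Let $Z$ be a standard Gaussian vector independent of the signs, and let $S_Z=\sum_j\e_j\langle v_j,Z\rangle$. Then $\gamma_q^qX^q=\E_Z|S_Z|^q$. By Minkowski's inequality in $L_{p/q}$, with norms taken over the signs,
\[
\gamma_q^q\|X\|_p^q\leq\E_Z\|S_Z\|_p^q\leq(C^*_{p,q})^q\,\E_Z\|S_Z\|_q^q=(C^*_{p,q})^q\gamma_q^q\|X\|_q^q.\tag*{$\square$}
\]

\section{Further remarks}

\subsection{Other exponents}
We conjecture that $C_{p,q}=C^*_{p,q}$ for all $0<q<p$. We have not proved this for $q>2$, nor for $q<\frac65$ with $p>4$. In the latter range, the obstacle is that the Fourier formula for the $p$th moment changes sign at $p=4$. The deficit in the AM--GM inequality is then no longer favourable for both moments at once.

\subsection{Arbitrary norms}
A conjecture of Kwapie\'n predicts that the best constants for Rademacher sums in any normed space are the scalar ones. Lata\l a and Oleszkiewicz \cite{LO} proved it for $(p,q)=(2,1)$. Our results identify the conjectured value in the ranges above. The example following Theorem \ref{thm:main} shows that a proof for all exponents would have to allow for extremisers other than two signs and the Gaussian limit.

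\end{document}
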